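\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Energy concentration with vorticity of one sign]{Energy concentration for the 2D incompressible Euler equation with vorticity of one sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth solutions of the 2D incompressible Euler equation with nonnegative vorticity whose initial data converge strongly in the energy norm, but which afterwards concentrate a positive amount of energy at one point. Thus energy defects can be created by the dynamics in Delort's class. The limit is a weak solution with strictly decreasing energy, and it is also a vanishing viscosity limit. The construction uses nested clusters of co-rotating concentrated vortices, whose motion is selected by Melnikov's method and the Poincar\'e--Miranda theorem.
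\end{abstract}

\maketitle
{\small{\bf Keywords:} Euler equation, vortex sheet data, energy defect, concentrated vortices, Melnikov method}

\section{Introduction and main results}

An ideal fluid in the plane is governed by
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \omega|_{t=0}=\omega_0,
\end{equation}
where $(x_1,x_2)^\perp=(x_2,-x_1)$. We put $\varrho=\omega/2\pi$ and
\[
\psi[\varrho](x)=-\int\log|x-y|\,\varrho(y)\,dy,\qquad H(\varrho)=\frac12\int\psi[\varrho]\,\varrho ,
\]
so that $u=\nabla^\perp\psi[\varrho]$. Smooth solutions conserve $H$. For two compactly supported vorticities with the same circulation,
\begin{equation}\label{kin}
\frac12\int\big(|u|^2-|\tilde u|^2\big)dx=2\pi\big(H(\varrho)-H(\tilde\varrho)\big).
\end{equation}

In the terminology of DiPerna and Majda \cite{DM}, vortex sheet data are those whose vorticity is a finite measure and whose velocity is in $L^2_{\rm loc}$. In this class the momentum equation is equivalent \cite{Del,Sch} to the identity
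\begin{equation}\label{weak}
\frac{d}{dt}\int\varphi\,\varrho=-\frac12\iint\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot\frac{(x-y)^\perp}{|x-y|^2}\,\varrho(x)\varrho(y)
\end{equation}
for all test functions $\varphi$. Weak solutions are obtained by approximating the data with smooth ones. The approximate velocities $u^k$ are bounded in $L^2_{\rm loc}$, and the weak limit of $\frac12|u^k|^2-\frac12|u|^2$ is called the \emph{energy defect}. This paper concerns the following question: if the vorticity has one sign and there is no defect at $t=0$, can a defect appear later?

We first recall what is known. Delort \cite{Del} proved that for vorticity of one sign the limit $u$ is a weak solution whether or not there is a defect, and Majda \cite{Maj} proved the same for the vanishing viscosity limit. Their arguments leave the question undecided, and it is listed as an open problem in Xin's ICM lecture \cite{Xin}. There is no defect if the vorticities are bounded in $L^p$ with $p>1$ \cite{DM}, or in $L(\log L)^\alpha$ with $\alpha>1/2$ \cite{LLT}. In these classes the standard approximations lead to solutions that conserve energy \cite{CLLS,Cia}. For vanishing viscosity limits on the torus, conservation of energy is equivalent to strong convergence \cite{LMP}. De Rosa and Park \cite{DP} showed that the viscous dissipation tends to zero in Delort's class, and noted that conservation of energy in the limit remains open. Numerical studies can be found in \cite{Lan,LMP}.

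The known examples do not answer the question. Regular vortex sheets, such as the co-rotating and traveling sheets that Cao, Qin and Zou \cite{CQZ} obtained from point vortices, conserve energy \cite{Shv}. The nonconservative flows of Bru\`e, Colombo and Kumar \cite{BCK} come from convex integration with dipoles, so their vorticity changes sign. The recent proofs of nonuniqueness \cite{Choi,Coi,HQSZ} use structures on infinitely many scales, but their vorticities are bounded in $L^p$ with $p>1$, which excludes a defect.

We show that the answer is yes.

\begin{theorem}\label{thm1}
There are nonnegative functions $\omega_0\in L^1(\R^2)$ and $\omega_0^k\in C_c^\infty(\R^2)$, supported in the unit disc and all with the same integral, such that the following hold.
\begin{enumerate}
\item[(i)] The velocity $u_0$ is in $L^2_{\rm loc}$, and
\[
\|\omega_0^k-\omega_0\|_{L^1}+\|u_0^k-u_0\|_{L^2(\R^2)}\to0,\qquad \sup_k\int\omega_0^k\,\big(\log(e+\omega^k_0)\big)^{1/2}<\infty .
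\]
\item[(ii)] The smooth solutions $\omega^k$ of \eqref{euler} with data $\omega_0^k$ converge in $C([0,1];L^1)$ to a nonnegative weak solution $\omega$. Moreover, $u^k\to u$ locally uniformly in $[0,1]\times(\R^2\setminus\{0\})$.
\item[(iii)] There is a Lipschitz function $\mathcal D$ with $\mathcal D(0)=0$ and $\mathcal D'\ge c>0$ a.e., such that for every $t\in[0,1]$
\[
\tfrac12|u^k(t)|^2dx\ \overset{*}{\rightharpoonup}\ \tfrac12|u(t)|^2dx+\mathcal D(t)\,\boldsymbol\delta_0,\qquad
\frac12\int\big(|u(t)|^2-|u_0|^2\big)dx=-\mathcal D(t),
\]
where $\boldsymbol\delta_0$ is the Dirac mass at the origin.
\end{enumerate}
\end{theorem}

The same defect appears in the inviscid limit. Hence a solution in Delort's class that is physically realizable in the sense of \cite{CLLS} can lose energy.

\begin{theorem}\label{thm2}
There are viscosities $\nu_k\to0$ such that the Navier--Stokes solutions $\tilde u^k$ with viscosity $\nu_k$ and data $u_0^k$ have nonnegative vorticity and satisfy, for every $t\in[0,1]$,
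\[
\tilde u^k(t)\rightharpoonup u(t)\ \text{ in }L^2_{\rm loc},\qquad
\tfrac12|\tilde u^k(t)|^2dx\overset{*}{\rightharpoonup}\tfrac12|u(t)|^2dx+\mathcal D(t)\,\boldsymbol\delta_0 .
\]
Their viscous dissipation $\nu_k\int_0^1\|\nabla\tilde u^k\|_{L^2}^2dt$ tends to zero.
\end{theorem}

\begin{remark}
By (i), the criterion of \cite{LLT} fails at the endpoint $\alpha=1/2$, even for exact solutions of one sign with strongly convergent data. Our datum $\omega_0$ is not supported on a curve, and the $\omega_0^k$ are not its mollifications. We do not decide whether a defect can arise from the mollifications of one fixed datum.
\end{remark}

The idea is as follows. A smooth vortex cannot shrink, but a family of many light vortices can. We use about $k^2$ nested levels. A level consists of two close pairs of small vortices, which rotate about the levels inside it. Each pair stays near an unstable equilibrium and exchanges its two members at prescribed angles. We call such an exchange a \emph{flip}. The flips of one level produce a mean quadrupole moment that does work on the next outer level. This locks the two rotations together like gears, with a ratio determined by the pattern of flips. We prescribe ratios that slowly increase beyond the $k$-th level. The deep levels are then forced to shrink, and the energy they need is drawn through the chain from the outer levels. No force is applied: the whole motion is selected by the initial positions of the vortices.

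Several ingredients come from elsewhere. Using homoclinic excursions to move energy goes back to Melnikov \cite{Mel} and Arnold \cite{Arn}; for slowly driven systems see Gelfreich and Turaev \cite{GT}. Lemma \ref{conf} follows the method of Meyer \cite{Mey}, which builds on \cite{MP,ISG}. The selection of data is an exit argument of Wa\.zewski type, and such an argument is also used in \cite{HQSZ}.

The paper is organized as follows. Section 2 treats a single concentrated vortex and a model cluster of point vortices. Section 3 constructs the Euler flows and proves Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section 4.

\section{Concentrated vortices and the model cluster}

We identify $\R^2$ with $\mathbb C$ and write $\D(a,r)$ for a closed disc. Fix a smooth, nonnegative, radial, nonincreasing function $F$ supported in $\D(0,1)$, with $\int F=1$. We use Riesz's inequality \cite[Theorem 3.7]{LL} in the form $H(f)\le H(f^*)$, where $f\ge0$ is bounded with compact support and $f^*$ is its symmetric decreasing rearrangement.

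\begin{lemma}\label{conf}
There is $K_0$ with the following property. Let $P\ge2$, $P^{-1}\le m\le1$, $0<\eta\le P^{-K_0}$ and $t_1\le1$. Let $f$ be a smooth solution on $[0,t_1]$ of
\[
\partial_tf+\nabla^\perp(m\psi[f]+\chi)\cdot\nabla f=0,\qquad f(0)=\eta^{-2}F\big((\cdot-B_0)/\eta\big),
\]
and let $B(t)=\int xf$. Suppose that $f(t)$ is supported in $\D(B(t),\eta^{1/8})$, and that on this disc
\[
|\nabla\chi|+|\nabla^2\chi|+|\nabla^3\chi|+|\partial_t\nabla^2\chi|\le P.
\]
Then $f(t)$ is supported in $\D(B(t),\frac12\eta^{1/8})$, and $0\le H(f(0))-H(f(t))\le\eta$.
\end{lemma}

\begin{proof}
Here $\lesssim$ hides factors $CP^C$, which are absorbed by any fixed power of $\eta$ when $K_0$ is large. Put $\Delta=H(f(0))-H(f(t))$, which is nonnegative by Riesz's inequality.

\emph{Step 1.} There is $A=A(F)$ such that, if $\Delta\le1$, the mass of $f$ outside some disc $\D(a,A\eta)$ is at most $\Delta$.

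To see this, scale to $\eta=1$. Since $H(f)\ge H(F)-1$, there is a point $a$ with $\psi[f](a)\ge-C$. As $f$ is bounded, $\int\log_+|y-a|\,f\le C$. So $\D(a,A/2)$ carries mass at least $1/2$ when $A$ is large. Let $f_2=f1_{|y-a|>A}$ and $f_1=f-f_2$. On the support of $f_2$ we have $\psi[f_1]\le C-\frac12\log(A/2)$. On the other hand, $f_1^*+f_2^*(\cdot-2)$ is a rearrangement of $F$, whence
\[
H(F)\ge H(f_1)+H(f_2)-(\log4)\textstyle\int f_2 .
\]
Therefore $\Delta\ge(\frac12\log(A/2)-C)\int f_2\ge\int f_2$.

\emph{Step 2.} Use the variable $y=x-B(t)$, and set
\[
W=m^{-1}\big(\chi(B+y)-\chi(B)-y\cdot\nabla\chi(B)\big),\qquad b=\int\nabla W\,f,\qquad I=\int|y|^2f .
\]
Then $|W|+|\partial_tW|\lesssim|y|^2$ and $|\nabla^2W|\lesssim1$. Since $\int yf=0$, also $|b|\lesssim I$. In the new variable, $f$ is transported by $m\nabla^\perp(\psi[f]+W-b\cdot y)$. Using $\int\nabla\psi[f]\,f=0$, we find
\[
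\frac d{dt}\Big(H(f)+\int Wf\Big)=\int\partial_tW\,f .
\]
Thus $\Delta\lesssim\sup_tI$, and in particular $\Delta\le1$. Step 1 gives $I\lesssim\eta^2+\eta^{1/4}\Delta$. It follows that $I+\Delta\lesssim\eta^2$ and $|a|\lesssim\eta$. Hence, with $\rho=\eta^{1/4}$, the mass outside $\D(0,\rho/2)$ is $\lesssim\eta^2$.

\emph{Step 3.} Let $\Phi=-\log|y|+W$. Along particle paths,
\begin{equation}\label{Phi}
\dot\Phi=\partial_tW+m\nabla\Phi\cdot\nabla^\perp\big(\psi[f]+\log|y|-b\cdot y\big).
\end{equation}
Split $f=f_{\rm in}+f_{\rm out}$ at a radius $\rho'\in\{\rho/2,2\rho\}$. By Taylor's formula, $\int yf=0$ and $I\lesssim\eta^2$,
\[
\big|\nabla(\psi[f_{\rm in}]+\log|y|)\big|\lesssim\eta^2\rho^{-3}\qquad\text{for }|y|\ge2\rho'.
\]
Take $\rho'=\rho/2$. Let $\varphi\ge0$ be a smooth function of $\Phi$ that vanishes for $|y|\le\rho$ and equals $1$ for $|y|\ge2\rho$. We use \eqref{Phi} and symmetrize the self-interaction of $f_{\rm out}$ as in \eqref{weak}. This gives
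\[
\Big|\frac d{dt}\int\varphi f\Big|\lesssim\eta^2(\rho^2+\eta^2\rho^{-4})+\eta^4\rho^{-2}\lesssim\eta^{5/2}.
\]
So the mass outside $\D(0,2\rho)$ is $\lesssim\eta^{5/2}$. Now take $\rho'=2\rho$. Then
\[
|\nabla\psi[f_{\rm out}]|\le C\big(\|f\|_\infty\|f_{\rm out}\|_1\big)^{1/2}\lesssim\eta^{1/4},
\]
and \eqref{Phi} gives $|\dot\Phi|\lesssim\eta^{1/8}$ for $|y|\ge\frac18\eta^{1/8}$. No particle can therefore reach $|y|=\frac12\eta^{1/8}$.
\end{proof}

Next we describe one level. Place point vortices of mass $m$ at $\pm z_1,\pm z_2$ and one of mass $M$ at the origin. Write $w_j=z_j^2=r_je^{i\theta_j}$. In the variable $w=z^2$, a particle driven by an even stream function $\Psi$ satisfies $\dot r=4\partial_\theta\Psi$ and $\dot\theta=-4\partial_r\Psi$. Hence
\begin{equation}\label{ham}
\dot r_j=\partial_{\theta_j}\mathcal H,\qquad\dot\theta_j=-\partial_{r_j}\mathcal H
\end{equation}
with
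\[
\mathcal H=ch,\qquad h=-\log(r_1r_2)-\mu\log|w_1-w_2|,\qquad c=2M+m,\qquad\mu=4m/c .
\]
The interaction energy of the five vortices is $\frac12mch-2m^2\log2$. Put
\[
Q=w_1+w_2,\qquad S=w_1^{-1}+w_2^{-1}.
\]
The stream function $-m\sum_j\log|w-w_j|$ of the four outer vortices equals
\begin{equation}\label{multi}
\begin{cases}\text{const}+m\re(Sw)+O(|w|^2/r_1^2),&|w|\ll r_1,\\ -2m\log|w|+m\re(Q/w)+O(r_1^2/|w|^2),&|w|\gg r_1,\end{cases}
\end{equation}
when $r_1$ and $r_2$ are comparable.

For small $\mu$ we use coordinates $r$, $\Theta$ and $x=(X,Y)$, defined by
\[
r_{1,2}=r(1\pm\sqrt\mu X),\qquad\theta_{1,2}=\Theta\pm\sqrt\mu\,Y .
\]
We identify $x$ with $-x$, which only relabels the vortices. The momenta conjugate to $\Theta$ and $Y$ are $2r$ and $2\mu rX$. With $\Omega=1+\mu/2$, we have
\begin{gather}
h=-2\Omega\log r+\mu\K(x)-\mu\log(2\sqrt\mu),\label{hK}\\
\K=-\frac{\log(1-\mu X^2)}\mu-\frac12\log\Big(X^2+(1-\mu X^2)\frac{\sin^2(\sqrt\mu Y)}\mu\Big),\notag\\
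Q=2re^{i\Theta}q(x),\qquad|S|=\frac2r\,\frac{|q(x)|}{1-\mu X^2},\qquad q=\cos(\sqrt\mu Y)+i\sqrt\mu X\sin(\sqrt\mu Y).\notag
\end{gather}
The equations of motion become $\dot r=0$ and
\[
\dot\Theta=\frac crG(x),\qquad\frac{dx}{d\Theta}=V(x),\qquad\text{where}\quad G=\Omega+\frac\mu2X\K_X,\quad V=\frac{(\K_Y,-\K_X)}{2G}.
\]
The functions $\K,q,G,V$ are analytic in $\mu$ up to $\mu=0$.

\begin{lemma}\label{loop}
For small $\mu\ge0$, the field $V$ has a saddle $x_*$ with eigenvalues $\pm\lambda$ close to $\pm\sqrt2$, and a homoclinic orbit $\gamma(\theta)$. There are $L>0$ and coordinates $(\alpha,\beta)$ near $x_*$, uniformly smooth in $\mu$, in which
\begin{gather*}
V=(\lambda\alpha,-\lambda\beta)+O(|\alpha\beta|),\qquad\K-\K(x_*)=\Gamma\alpha\beta,\quad C^{-1}\le|\Gamma|\le C,\\
\gamma(\theta)=(e^{\lambda\theta},0)\ \text{ for }\theta\le-L,\qquad\gamma(\theta)=(0,e^{-\lambda\theta})\ \text{ for }\theta\ge L.
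\end{gather*}
The quantities
\[
a_\mu=\int_\R e^{i\theta}\Big(\frac qG(\gamma(\theta))-\frac1\Omega\Big)d\theta,\qquad s_\mu(\theta)=\frac{|q|}{1-\mu X^2}(\gamma(\theta))
\]
are real, $s_\mu$ is even, and
\[
a_\mu\ge\mu/C,\qquad s_\mu'(1)\ge\mu/C,\qquad\|s_\mu-1\|_{C^2}+\int_\R\Big|\frac1{G(\gamma)}-\frac1\Omega\Big|\le C\mu .
\]
\end{lemma}

\begin{proof}
For $\mu=0$ we have $\K=X^2-\frac12\log|x|^2$, and the equations are
\[
X'=-\frac Y{2|x|^2},\qquad Y'=-X+\frac X{2|x|^2}.
\]
The saddles $(\pm2^{-1/2},0)$ have eigenvalues $\pm\sqrt2$. They are joined by the arc $2|x|^2=e^{2X^2-1}$, $Y>0$, which is a loop after the identification. The arc crosses $X=0$ transversally, and $\K$ is even in $X$, so the arc persists for small $\mu$. We take $X(0)=0$, so that $X$ is odd and $Y$ is even. Then $a_\mu$ is real and $s_\mu$ is even.

Let $P^u$ and $P^s$ be the analytic parametrizations of the local unstable and stable curves that linearize the flow on them, normalized to match $\gamma$. The coordinates are given by $x=P^u(\alpha)+P^s(\beta)-x_*$. The upper bounds follow from smoothness in $\mu$ and the exponential convergence of $\gamma$ to $x_*$.

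For the lower bounds, let $p=1-2|x|^2$ along the loop with $\mu=0$. It is even, and decreases on $(0,\infty)$ from $p_0=1-1/e$ to $0$. Moreover,
\[
p'=4XY,\qquad2X^2=1+\log(1-p),\qquad2Y^2=-p-\log(1-p).
\]
As $\mu\to0$, the function $(s_\mu-1)/\mu$ tends to $X^2-\frac12Y^2=\frac12+\frac14p+\frac34\log(1-p)$. This has positive derivative at $\theta=1$.

Next, $-\frac12X\K_X=XY'=\frac12(XY)'+\frac12(\frac12-X^2)$. Integrating by parts, we obtain
\[
\lim_{\mu\to0}\frac{a_\mu}\mu=\int_\R e^{i\theta}\Big(iXY-\frac{Y^2}2+XY'\Big)d\theta=\frac34\int_0^\infty p\cos\theta\,d\theta=\frac34\int_0^{p_0}\sin\theta(p)\,dp ,
\]
where $\theta(p)$ is the inverse function. The formulas for $X^2$ and $Y^2$ give
\[
2p^2(1-p/p_0)\le(p')^2\le8/27<p_0^2 .
\]
Thus $1-p/p_0\le\theta(p)\le\sqrt2\operatorname{arccosh}\sqrt{p_0/p}$. In particular, $\theta\le\pi/2$ for $p\ge p_0/2$, and $\theta\le\pi$ for $p\ge p_0/20$. The last integral is therefore at least $p_0(\frac1{4\pi}-\frac1{20})>0$.
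\end{proof}

\section{Existence of Euler flows with an energy defect}

Fix a large integer $n_0$ and put $\delta_*=e^{-n_0^2}$. Let $k>n_0$ and $N=k^2$. The index $k$ is suppressed until the proof of Theorem \ref{thm1}.

In statements about level $n$, the notations $A\lesssim B$ and $A=O(B)$ mean $|A|\le Cn^CB$. The symbol $o(1)$ denotes a quantity that tends to $0$ as $n\to\infty$. All constants are independent of $n$, $n_0$ and $k$.

\subsection*{Masses and scales}
Set $M_n=n^{-2}$ and
\[
m_n=\frac{M_n-M_{n+1}}4,\qquad c_n=2M_{n+1}+m_n,\qquad\mu_n=\frac{4m_n}{c_n},\qquad E_n=m_nc_n\Omega_n ,
\]
where $\Omega_n=1+\mu_n/2$. Then $m_n\sim\frac12n^{-3}$, $\mu_n\sim n^{-1}$ and $E_n\sim n^{-5}$. For $T\in[0,3]$ define
\[
L_n(T)=n^2+\delta_*Tk^3\Big(1-\frac kn\Big)_+,\qquad\eps_n=e^{-L_n},\qquad R_n=\prod_{j<n}\eps_j ,
\]
and extend these functions by constants outside $[0,3]$. The number $R_n(T)$ is the intended squared radius of level $n$. It is constant for $n\le k$. For $n\ge n_0-20$ we have
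\[
L_n+2n\le L_{n+1}\le1.1L_n,\qquad L_n\le n^3 .
\]
Consequently, for $n\ge n_0$,
\begin{equation}\label{scales}
\eps_{n+1}\le e^{-2n}\eps_n,\quad\ \eps_{n-1}\le\eps_n^{0.9},\quad\ \eps_{n-1}\eps_{n-2}\le\eps_n^{1.7},\quad\ R_n\le\eps_n^5,\quad\ |\partial_T\log R_n|\le n^4 .
\end{equation}
We also use the tolerance $\delta_n=e^{-\sqrt n}$. It is smaller than every power of $1/n$, while each of its powers is much larger than $e^{-n}$.

The vorticity is an even function $\varrho=\sum_{n=n_0}^{N+1}\varrho_n$.
\begin{itemize}
\item For $n_0<n\le N$, the level $\varrho_n$ consists of four blobs of mass $m_n$.
\item The outermost level $\varrho_{n_0}$ consists of two blobs of mass $2m_{n_0}$.
\item The last level $\varrho_{N+1}$ is one blob of mass $M_{N+1}$, centered at the origin.
\end{itemize}
Initially each blob of level $n$ is a multiple of a translate of $F(\cdot/\eta_n)$, where $\eta_n=R_n(3)^K$ and $K=\max(5K_0,100)$. The blobs are then transported by the smooth solution of \eqref{euler}.

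The centers of mass of level $n$ define $w_{n,j}$, $r_n$, $\Theta_n$, $x_n$, $Q_n$ and $S_n$ as in Section 2, with $\mu=\mu_n$. For $n=n_0$ we put $w_{n,1}=w_{n,2}$ and $r_n=|w_{n,1}|$. For $n_0<n\le N$, let
\[
\vt_n=\Theta_n+\arg S_{n-1},
\]
lifted continuously to $\R$. Thus $Q_nS_{n-1}=2r_n|S_{n-1}|e^{i\vt_n}q(x_n)$.

\subsection*{The pattern of flips}
Let $\ell_n=4\pi n^4$. We call $[j\ell_n,(j+1)\ell_n]$, $j\ge0$, the $j$-th \emph{cell} of level $n$. Define
\[
\hat c_n=c_n\Big(\frac1{\Omega_n}+\frac1{\ell_n}\int_\R\Big(\frac1{G(\gamma)}-\frac1{\Omega_n}\Big)\Big)^{-1},\qquad A_n(T)=\int_0^T\frac{\hat c_n}{R_n}.
\]
Level $n$ is to flip once in each cell, at the angle
\[
\vt_{n,j}=(j+\tfrac12)\ell_n+\tfrac\pi2(1-b_{n,j}),\qquad\text{so that}\quad e^{i\vt_{n,j}}=b_{n,j}\in\{\pm1\}.
\]
The signs are fixed in advance, by induction on $n$. We take $b_{n_0+1,j}=1$ for all $j$, and
\begin{equation}\label{bits}
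b_{n+1,i}=-1\iff\big|A_n\big(A_{n+1}^{-1}(i\ell_{n+1})\big)-\vt_{n,j}\big|\le1\ \text{ for some }j .
\end{equation}

\subsection*{Deviations from the pattern}
Each level carries a clock $T_n(t)=A_n^{-1}(\vt_n(t))$. From now on $T=T_N(t)$, and $\eps_n$, $R_n$ are evaluated at $T$ unless stated otherwise. Put
\[
y_n=\log\frac{r_n}{R_n},\qquad\bar E_n=\sum_{j=n}^NE_j,\qquad Z_n=\frac1{\bar E_n}\sum_{j=n}^NE_jy_j .
\]
For $n_0<n<N$, the mismatches in phase and in size between levels $n$ and $n+1$ are
\[
\sigma_n=A_n(T_{n+1})-\vt_n,\qquad v_n=y_n-Z_{n+1}=\frac{\bar E_n}{\bar E_{n+1}}(y_n-Z_n).
\]
We combine them into
\[
\zeta_n^\pm=\sqrt n\,\Big(\sigma_n\pm\frac{v_n}{\kappa_n}\Big),\qquad\text{where}\quad\kappa_n^2=\frac{32\,\bar E_n\,m_{n+1}\,a_{\mu_{n+1}}\,s'_{\mu_n}(1)}{\bar E_{n+1}\,c_n\,\ell_n\ell_{n+1}}\,\eps_n .
\]
By Lemma \ref{loop}, $\eps_n\lesssim\kappa_n^2\lesssim\eps_n$.

We also measure the timing of the flips. Fix $n$ and drop it from the notation. The $j$-th \emph{waiting interval} is $[\vt_{j-1}+L,\vt_j-L]$, and it starts at $0$ if $j=0$. Let $\chi_j(\vt)\in[0,1]$ be continuous, supported in this interval, and equal to $1$ except within distance $1$ of $\vt_{j-1}+L$ or $\vt_j-L$. Put
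\[
\alpha_j=e^{\lambda(\vt-\vt_j)},\qquad D_n=\eps_{n-1}\delta_n^{-3},\qquad e_0=1,\qquad e_{j+1}=e_jb_j\sgn\Gamma .
\]
Let $(\alpha,\beta)$ be the coordinates of $x_n$ from Lemma \ref{loop}. We define
\[
\xi_n=e_j\chi_j\,\frac{\alpha-\alpha_j}{\delta_n\alpha_j+D_n}
\]
in the $j$-th waiting interval, and $\xi_n=0$ outside the waiting intervals.

The functions $\xi_n$ $(n_0<n\le N)$ and $\zeta_n^+$ $(n_0<n<N)$ will be called the \emph{monitors}. At $t=0$ we require
\[
r_{n_0}=R_{n_0},\qquad\Theta_{n_0}=0,\qquad y_N=0,\qquad\text{and }\ \vt_n=0,\ \beta(x_n)=0\ \text{ for }n_0<n\le N.
\]
The remaining coordinates $\alpha(x_n)$ and $v_n$ are determined by the initial values of the monitors. We let these values range over the cube $\mathcal Q=[-\frac32,\frac32]^{2(N-n_0)-1}$. Note that $\sigma_n(0)=0$.

Fix a small absolute constant $c_*>0$. Let $t_*\le1$ be the largest time up to which all monitors have modulus at most $2$ and, for all $n$ for which they make sense, the following hold:
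\begin{equation}\label{boot}
\begin{gathered}
\text{each blob of level $n$ lies within $\eta_n^{1/8}$ of its center},\\
|y_n|\le\tfrac1{10},\qquad|\zeta_n^-|\le3,\qquad|x_n-\gamma(\vt_n-\vt_{n,j})|\le c_*\ \text{ in the $j$-th cell}.
\end{gathered}
\end{equation}
We stop at the first time at which equality occurs in any of these conditions. All of them are strict at $t=0$. The next three lemmas hold on $[0,t_*]$, and together they show that \eqref{boot} remains strict there.

Let
\[
H_n=H(\varrho_{\le n})-M_{n+1}\int\log|x|\,\varrho_{\le n},\qquad\text{where}\quad\varrho_{\le n}=\sum_{j\le n}\varrho_j .
\]
This is the energy obtained by replacing the levels inside level $n$ with a point vortex and omitting its self-energy.

\begin{lemma}\label{eqs}
Each blob of level $n$ lies within $\frac12\eta_n^{1/8}$ of its center. For $n_0<n\le N$,
\begin{gather}
\dot\vt_n=\frac{c_n}{r_n}\big(G(x_n)+O(\eps_{n-1})\big),\qquad\frac{dx_n}{d\vt_n}=V(x_n)+O(\eps_{n-1}),\label{shape}\\
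\dot r_n=-2m_{n-1}\im(Q_nS_{n-1})+O(\eps_n),\label{torque}\\
\frac d{dt}\Big(c_nh+4m_{n-1}\re(Q_nS_{n-1})\Big)=-4m_{n+1}\re(Q_{n+1}\dot S_n)+O(\eps_n^{3/2}/r_n),\label{work}
\end{gather}
where $h$ is evaluated at level $n$ and $Q_{N+1}=0$. Moreover, $\frac12\le\dot T\le2$, and
\begin{gather}
H_n-H_{n-1}=-E_n\log r_n+C_n+O\big(\eps_{n-1}+|\K(x_n)-\K(x_*)|\big),\label{Hn}\\
H(\varrho)-H_N=C_{N+1}+O(\eps_N),\qquad|\dot H_{n-1}|\lesssim\eps_{n-1}^2/r_n.\label{Hdot}
\end{gather}
The numbers $C_n$ do not depend on $t$. They satisfy $|C_n|\le Cm_n^2\log(1/\eta_n)$ for $n\le N$, and $|C_{N+1}|\le CM_{N+1}^2\log(1/\eta_{N+1})$.
\end{lemma}

\begin{proof}
A blob of level $n$ is at distance at least $R_n(3)$ from all the other blobs. Let $\chi$ be their stream function. Near our blob, the spatial derivatives of $\chi$ of orders one to three are bounded by $CR_n(3)^{-3}$. Apply \eqref{weak} to $\varphi(y)=\partial_x^2\log|x-y|$, cut off near our blob. This gives $|\partial_t\nabla^2\chi|\le CR_n(3)^{-4}$. Hence Lemma \ref{conf} applies with $P=R_n(3)^{-5}$.

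A center moves with the average velocity induced by the other blobs. By \eqref{multi}, level $n$ therefore obeys \eqref{ham} with
\[
\mathcal H=c_nh+4m_{n-1}\re(Q_nS_{n-1})+4m_{n+1}\re(Q_{n+1}S_n),
\]
up to an error in $r_n\dot w_{n,j}/w_{n,j}$. The levels outside level $n-1$ contribute $O(\eps_{n-1}\eps_{n-2})$ to this error, because the vorticity is even. The higher terms of level $n-1$ contribute $O(\eps_{n-1}^2)$. The remaining terms of the inner levels, and the finite size of the blobs, contribute $O(\eps_n^2)$. By \eqref{scales}, the error is $O(\eps_n^{3/2})$.

The two coupling terms in $\mathcal H$ are $O(\eps_{n-1})$ and $O(\eps_n)$ respectively. Also $\dot S_{n-1}/S_{n-1}=O(\eps_{n-1}/r_n)$. This yields \eqref{shape} and \eqref{torque}. It also yields \eqref{work}, by the antisymmetry of the Poisson bracket. The bounds on $\dot T=R_N\dot\vt_N/\hat c_N$ follow.

For the energy, write
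\[
H_n-H_{n-1}=\Big(H(\varrho_n)-M_{n+1}\int\log|x|\,\varrho_n\Big)+\int\big(\psi[\varrho_n]+4m_n\log|x|\big)\varrho_{\le n-1}.
\]
The last integral is $O(\eps_{n-1})$ by evenness. The first term is the sum of the self-energies of the blobs and $\frac12m_nc_nh-2m_n^2\log2$, up to $O(\eps_n^2)$. The self-energies are constant up to $\eta_n$, by Lemma \ref{conf}. Now \eqref{hK} gives \eqref{Hn}. The expansion of $H(\varrho)-H_N$ is obtained in the same way.

Finally, put $\Psi=\psi[\varrho-\varrho_{\le n-1}]+M_n\log|x|$. The transport equation gives
\[
\dot H_{n-1}=\int\nabla\big(\psi[\varrho_{\le n-1}]-M_n\log|x|\big)\cdot\nabla^\perp\Psi\ \varrho_{\le n-1}.
\]
For $|x|^2\ge r_{n-1}/4$ we have $|\nabla\Psi|/|x|+|\nabla^2\Psi|\le Cr_n/r_{n-1}^2$. Symmetrizing as in \eqref{weak} gives the last bound in \eqref{Hdot}.
\end{proof}

We say that a monitor \emph{does not reverse} if, on $[0,t_*]$, it does not take both a value greater than $1$ and a value less than $-1$. The next lemma shows that a mistimed flip is always detected in the following waiting interval.

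\begin{lemma}\label{flip}
Let $n_0<n\le N$. Then $|\K(x_n)-\K(x_*)|\lesssim\eps_{n-1}$, and $|x_n-\gamma(\vt_n-\vt_{n,j})|\lesssim\delta_n$ in the $j$-th cell. The monitor $\xi_n$ does not reverse. Over a complete $j$-th cell,
\begin{equation}\label{output}
\int Q_nS_{n-1}\,dt=\frac{2r_n^2|S_{n-1}|}{c_n}\,a_{\mu_n}\big(b_{n,j}+O(\delta_n)\big),
\end{equation}
where $r_n$ and $S_{n-1}$ may be evaluated at any time in the cell. Over any time interval,
\begin{equation}\label{clock}
\Big|\Delta\vt_n-\int\frac{\hat c_n}{r_n}\big(1+O(D_n)\big)dt\Big|\le C\mu_n ,
\end{equation}
where $\Delta$ denotes the increment.
\end{lemma}

\begin{proof}
Drop the index $n$, and write $d=\eps_{n-1}$, $S=S_{n-1}$ and $m=m_{n-1}$. A cell lasts a time $O(r)$. During a cell, $d$, $r$ and $|S|$ therefore change by a relative amount $O(d)$. Note also that $e^{-\lambda\ell/3}\le d^2$.

\emph{Step 1: the orbit in a cell.} Suppose that $|\alpha|\le3D$ and $|\beta|\lesssim d$ at the start of the $j$-th cell. This is true for $j=0$. At that time $|\K-\K(x_*)|\lesssim Dd$. Since $d\K/d\vt=O(d)$ by \eqref{shape}, we get $|\K-\K(x_*)|\lesssim d$ throughout the cell, with a constant independent of $j$. In the waiting intervals it follows that $|\alpha\beta|\lesssim d$, and so
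\begin{equation}\label{lin}
\frac{d\alpha}{d\vt}=\lambda\alpha+O(d),\qquad\frac{d\beta}{d\vt}=-\lambda\beta+O(d).
\end{equation}
Thus $|\beta|\lesssim d$ before the flip. Up to $\vt_j-L-1$, the monitor gives $|\alpha-\alpha_j|\le2(\delta\alpha_j+D)$.

If the angle $\vt_j-L-1$ is reached, write $\alpha=e^{\lambda\tau_j}\alpha_j$ there, so that $|\tau_j|\lesssim\delta$. Integrate \eqref{lin} backwards from that point, and use Gronwall's inequality forwards up to $\vt_j+L+1$. After that, use \eqref{lin} for $\beta$ and the monitor for $\alpha$, which gives $|\alpha|\le3D$. We obtain
\begin{equation}\label{close}
x=\gamma(\vt-\vt_j+\tau_j)+O(D)
\end{equation}
in the cell, and more precisely
\begin{equation}\label{beta}
\beta=e^{-\lambda(\vt-\vt_j+\tau_j)}+O(d)\qquad\text{for }\vt\ge\vt_j+L.
\end{equation}
In particular our supposition holds at the start of the next cell, and the first two assertions follow by induction.

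By \eqref{shape} and \eqref{close}, the integral of $\hat c/r$ over a complete cell is $\ell+O(D)$. This is the reason for the definition of $\hat c$. Over a part of a cell, the integral differs from $\Delta\vt$ by at most $C\mu$, by Lemma \ref{loop}. This proves \eqref{clock}.

Similarly, integrating from the start of the cell to an angle $\vt\ge\vt_j+L$ in it, we find
\begin{equation}\label{partial}
\int QS\,dt=\frac{2r^2|S|}c\Big(\frac{e^{i\vt}-1}{i\Omega}+a_\mu b_je^{-i\tau_j}+O\big(e^{-\lambda(\vt-\vt_j)}+D\big)\Big).
\end{equation}
At the end of the cell $e^{i\vt}=1$, and we obtain \eqref{output}.

\emph{Step 2: the effect of a flip.} Consider an angle $\vt\ge\vt_j+L$ in the $j$-th cell at which either $|\alpha|\ge D/2$ or the cell ends. Then $|\beta|\lesssim\delta^3$, so $e^{-\lambda(\vt-\vt_j)}\lesssim\delta^3$ by \eqref{beta}. Taking increments from the start of the cell, \eqref{torque} and \eqref{partial} give
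\[
2c\Omega\,\Delta\log r=8mr|S|\big(\cos\vt-1+\Omega a_\mu b_j\sin\tau_j\big)+O(d\delta^3).
\]
We used here that $\eps_n\le e^{2-2n}d$. Also,
\[
\Delta\big(4m\re(QS)\big)=8mr|S|(\cos\vt-1)+O(d\delta^3).
\]
By \eqref{work}, the increment of $ch+4m\re(QS)$ is $O(\eps_n)$. Hence \eqref{hK} yields the Melnikov formula
\begin{equation}\label{mel}
c\mu\big(\K-\K(x_*)\big)=8mr|S|\,\Omega a_\mu\,b_j\sin\tau_j+O(d\delta^3).
\end{equation}
The coefficient of $b_j\sin\tau_j$ is positive and $\gtrsim d$.

\emph{Step 3: no reversal.} Suppose that $|\xi|>1$ at some time in the $j$-th waiting interval, and let $\iota$ be the sign of $\alpha-\alpha_j$ at that time. The function $\iota(\alpha-\alpha_j)-\delta\alpha_j$ then exceeds $D$. By \eqref{lin} it increases during the rest of the interval, so $\xi$ keeps its sign there. If the end of the interval is reached, we get $\iota\tau_j\ge\delta/2$.

In that case, at every angle considered in Step 2, formula \eqref{mel} shows that $\Gamma\alpha\beta$ has the sign $\iota b_j$ and modulus $\gtrsim d\delta$. At the end of the cell we would have $|\alpha\beta|\lesssim Dd$, so $t_*$ occurs before the cell ends.

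Suppose that $|\xi|>1$ at some time in the next waiting interval. Since $\alpha_{j+1}\le d^2$, we have $D/2\le|\alpha|\le3D$ at that time. Therefore $|\beta|\gtrsim\delta^4$, and $\beta>0$ by \eqref{beta}. It follows that $\alpha-\alpha_{j+1}$ has the sign $\iota b_j\sgn\Gamma$. So $\xi$ has the sign $\iota e_j$, as before.
\end{proof}

From now on the term $|\K(x_n)-\K(x_*)|$ in \eqref{Hn} can be omitted. Summing \eqref{Hn} and using the conservation of $H(\varrho)$, we get
\[
\sum_{j=n}^NE_j\log r_j=H_{n-1}+\text{const}+O(\eps_{n-1}).
\]
Moreover, $\sum_jE_j|\partial_T\log R_j|\le C\delta_*k^3\sum_{j>k}j^{-4}\le C\delta_*$. Thus, on any time interval,
\begin{equation}\label{Z}
|\Delta Z_n|\lesssim|\Delta H_{n-1}|+\max\eps_{n-1}+\delta_*\Delta t .
\end{equation}
We now show that consecutive levels are locked together, and that the lock is hyperbolic.

\begin{lemma}\label{lock}
For $n_0<n<N$, the monitor $\zeta_n^+$ does not reverse, and $|\zeta_n^-|\le2$. Moreover, $|y_n|\le\frac1{20}$ for $n_0\le n\le N$.
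\end{lemma}

\begin{proof}
By the definition of $t_*$, we have $|\sigma_n|\le3n^{-1/2}$ and $|v_n|\le3\kappa_nn^{-1/2}$. The difference $y_{n+1}-Z_{n+1}$ is $v_{n+1}\bar E_{n+2}/\bar E_{n+1}$, or zero if $n+1=N$. So \eqref{scales} gives
\begin{equation}\label{yv}
y_n-y_{n+1}=v_n+O(e^{-n}\eps_n^{1/2}).
\end{equation}
The bound on $\sigma_j$ gives $|T_{j+1}-T_j|\lesssim R_j(0)$. By the last inequality in \eqref{scales}, the values of $R_j$ at $T_j$, $T_{j+1}$ and $T$ are then comparable. Summing over $j>n$, we obtain $|T_{n+1}-T|\lesssim R_{n+1}$.

Consider a time interval $J$ on which $\Delta\vt_n\le1/\kappa_n$, with $\kappa_n$ evaluated at its starting point. Its length is $O(\eps_n^4)$. On $J$ the quantities $R_n$, $R_{n+1}$ and $\kappa_n$ are thus constant up to a relative error $O(\eps_n^4)$, whether they are evaluated at $T$ or at $T_{n+1}$. We claim that on $J$
\begin{equation}\label{sys}
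\Delta\sigma_n=\int v_n\,d\vt_n+o(n^{-1/2}),\qquad\Delta v_n=\kappa_n^2\int\sigma_n\,d\vt_n+o(\kappa_nn^{-1/2}).
\end{equation}

Apply \eqref{clock} to the levels $n$ and $n+1$. This gives
\[
\Big|\Delta\sigma_n-\int\frac{\hat c_n}{r_n}\big(e^{y_n-y_{n+1}}-1+O(D_n)\big)dt\Big|\le C\mu_n .
\]
We have $D_n\le\eps_n^{0.8}$ and $\hat c_n\,dt/r_n=(1+o(1))\,d\vt_n$. Together with \eqref{yv}, this proves the first equation in \eqref{sys}. It also shows that $\sigma_n$ varies by at most $C\mu_n$ during one cell of level $n$.

For the second equation, \eqref{work} and \eqref{hK} give
\begin{equation}\label{dlog}
2c_n\Omega_n\,\Delta\log r_n=4m_{n+1}\int\re\Big(Q_{n+1}S_n\,\frac{\dot S_n}{S_n}\Big)dt+O(\eps_n^{0.9}).
\end{equation}
Up to an error $O(\eps_{n-1}/r_n)$, the ratio $\dot S_n/S_n$ is $c_n/r_n$ times a smooth function of $x_n$. It is therefore constant up to $O(\eps_{n-1}/r_n)$ during a cell of level $n+1$. In the $j$-th cell of level $n$, Lemma \ref{flip} gives
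\[
\frac d{dt}|S_n|=\frac2{r_n}\big(s_{\mu_n}'(\vt_n-\vt_{n,j})+O(\delta_n)\big)\dot\vt_n .
\]
A cell of level $n+1$ lasts a time $r_{n+1}(\ell_{n+1}+O(D_{n+1}))/\hat c_{n+1}$. Apply \eqref{output} in each such cell, and note that $r_{n+1}/r_n=\eps_n(1+O(\eps_n^{1/2}))$. We find that the $j$-th cell of level $n$, if complete, contributes
\[
\frac{4\hat c_{n+1}a_{\mu_{n+1}}\eps_n}{c_{n+1}\ell_{n+1}}\Big(\int b\,s_{\mu_n}'(\vt_n-\vt_{n,j})\,d\vt_n+O(\delta_n)\Big)
\]
to the integral in \eqref{dlog}. Here $b$ is the sign $b_{n+1,i}$ of the current cell of level $n+1$.

By \eqref{bits} and the definition of $\sigma_n$, we have $b=-1$ exactly on an interval whose endpoints are within $C\mu_n$ of $\vt_{n,j}-\sigma_n\pm1$. The function $s_{\mu_n}$ is even. Using the bounds of Lemma \ref{loop}, we obtain
\begin{align*}
\int b\,s_{\mu_n}'\,d\vt_n&=-2\big(s_{\mu_n}(1-\sigma_n)-s_{\mu_n}(1+\sigma_n)\big)+o(\mu_nn^{-1/2})\\
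&=4s_{\mu_n}'(1)\big(\sigma_n+o(n^{-1/2})\big).
\end{align*}
The incomplete cells at the ends of $J$ contribute $O(\eps_n)$. Summing over the cells, and recalling the definition of $\kappa_n$, we get
\[
\frac{\bar E_n}{\bar E_{n+1}}\,\Delta y_n=\kappa_n^2\int\sigma_n\,d\vt_n+o(\kappa_nn^{-1/2}).
\]
By \eqref{Hdot} and \eqref{Z}, $|\Delta Z_n|\lesssim\eps_{n-1}^2/\kappa_n+\eps_{n-1}+\eps_n^4\lesssim\eps_n^{0.9}$. This proves \eqref{sys}.

Let $t_1$ be the starting point of $J$, and put $s=\kappa_n(\vt_n(t)-\vt_n(t_1))\in[0,1]$. By \eqref{sys} and Gronwall's inequality,
\[
\zeta_n^\pm(t)=e^{\pm s}\zeta_n^\pm(t_1)+o(1).
\]
If $|\zeta_n^+(t_1)|>1$, then $\zeta_n^+$ keeps its sign, and $t_*$ occurs before $s=1$ because $e>2$. So $\zeta_n^+$ does not reverse. Since $|\zeta_n^-(0)|\le\frac32$, iterating over consecutive intervals gives $|\zeta_n^-|\le2$.

It remains to bound $y_n$. The moment $\int|x|^2\varrho$ is conserved, and the levels $n>n_0$ contribute $O(R_{n_0+1})$ to it. Hence $y_{n_0}=O(\eps_{n_0})$. Up to $O(\eps_{n_0})$, the energy $H_{n_0}$ is a constant plus a multiple of $\log r_{n_0}$, so it varies by $O(\eps_{n_0})$. By \eqref{Z}, $Z_{n_0+1}$ varies by $O(\eps_{n_0})$ as well. By \eqref{yv}, all the $y_n$ with $n>n_0$ are within $O(\eps_{n_0}^{1/2})$ of each other. As $y_N(0)=0$, they are all $O(\eps_{n_0}^{1/2})$.
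\end{proof}

\begin{lemma}\label{select}
There is a point of $\mathcal Q$ for which $t_*=1$.
\end{lemma}

\begin{proof}
By Lemmas \ref{eqs}--\ref{lock}, the conditions \eqref{boot} are strict on $[0,t_*]$. So either $t_*=1$, or some monitor has modulus $2$ at $t_*$. List the monitors as $g_i(z,t)$, where $z\in\mathcal Q$ and $g_i(z,0)=z_i$. Set
\[
\mathcal F_i(z)=\int_0^{t_*(z)}\Big(2-\max_{l}\max_{s\le t}|g_l(z,s)|\Big)\,\sgn(g_i)\,\big(|g_i|-1\big)_+\,dt .
\]
Smooth Euler flows depend continuously on their data. The first factor in the integral is nonincreasing, and it vanishes when a monitor reaches modulus $2$. Hence $\mathcal F$ is continuous on $\mathcal Q$.

No monitor reverses, so each integrand has one sign. In particular, $\pm\mathcal F_i>0$ on the face $z_i=\pm\frac32$. By the Poincar\'e--Miranda theorem, a continuous map with this property has a zero in the cube. At a zero, every integrand vanishes identically. All monitors then have modulus at most $1$ on $[0,t_*]$, and so $t_*=1$.
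\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.}
For each $k$, let $\omega^k=2\pi\varrho^k$ be the solution given by Lemma \ref{select}. All these solutions are supported in $\D(0,\frac12)$ and have circulation $2\pi M_{n_0}$. The definition of $\eta_n$ gives
\begin{equation}\label{eta}
\log(1/\eta_n)\le C\big(n^3+k^3n\,1_{n>k}\big).
\end{equation}
Since $N=k^2$, it follows that
\[
\sum_{n\le N}m_n\big(\log(1/\eta_n)\big)^{1/2}+M_{N+1}\big(\log(1/\eta_{N+1})\big)^{1/2}\le C.
\]
This is the uniform bound in (i).

For fixed $n$ and $k\ge n$, the numbers $R_n$ and $\eta_n$ do not depend on $k$. Near a blob of level $n$, every spatial derivative of the velocity induced by the other blobs is bounded uniformly in $k$. The classical estimates for smooth solutions \cite{MB} then bound $\varrho_n^k$ in $C^1([0,1]\times\R^2)$, uniformly in $k$. We pass to a subsequence along which every $\varrho_n^k$ converges uniformly, and $T^k$ converges uniformly to a function $T$. Then $T(0)=0$ and $\frac12\le\dot T\le2$.

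The levels inside level $j$ have total mass $M_{j+1}$ and lie in $\D(0,R_j(0)^{1/2})$. Hence $\varrho^k\to\varrho:=\sum_{n\ge n_0}\varrho_n$ in $C([0,1];L^1)$, and $u^k\to u$ locally uniformly away from the origin. The identity \eqref{weak} passes to the limit because its kernel is bounded.

We now compute the energy. Let $n_0\le j\le k$ and sum \eqref{Hn} over $j<n\le N$. By \eqref{eta},
\[
\sum_{n=j+1}^{N+1}|C_n|\le C\big(j^{-2}+k^{-1}\big).
\]
Furthermore,
\[
-\log r_n=\sum_{i<n}i^2+\delta_*T^kk^3\sum_{i<n}\Big(1-\frac ki\Big)_+-y_n ,
\]
and $\sum_{n>j}E_nn^3\le C/j$. Therefore
\begin{equation}\label{tail}
\big|H(\varrho^k)-H_j^k(t)-\Lambda_kT^k(t)\big|\le\frac Cj,\qquad\text{where}\quad\Lambda_k=\delta_*k^3\sum_{k<i<N}\Big(1-\frac ki\Big)\bar E_{i+1}.
\end{equation}
Since $E_n\sim n^{-5}$ and $N/k\to\infty$,
\[
\Lambda_k\to\delta_*\int_1^\infty\Big(1-\frac1s\Big)\frac{ds}{4s^4}=\frac{\delta_*}{48}.
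\]

For fixed $j$, the energy $H_j^k(t)$ converges to the corresponding energy $H_j(t)$ of $\varrho(t)$. In particular, \eqref{tail} shows that $H(\varrho^k)$ is bounded. We may assume that it converges to a number $H_\infty$. Next,
\[
|H_j-H(\varrho_{\le j})|\le CM_{j+1}\sum_{n\le j}m_nn^3\le C/j ,
\]
and $H(\varrho_{\le j})\to H(\varrho)$ by monotone convergence. Letting $k\to\infty$ and then $j\to\infty$ in \eqref{tail}, we obtain
\begin{equation}\label{loss}
H(\varrho(t))=H_\infty-\frac{\delta_*}{48}\,T(t),\qquad t\in[0,1].
\end{equation}
Thus $u\in L^\infty([0,1];L^2_{\rm loc})$ is a weak solution, and (ii) is proved.

Put $\mathcal D=\pi\delta_*T/24$. The second formula in (iii) follows from \eqref{kin} and \eqref{loss}. The same two identities give
\[
\frac12\int\big(|u^k(t)|^2-|u(t)|^2\big)dx\to\mathcal D(t).
\]
The integrand tends to zero locally uniformly away from the origin. It is uniformly bounded by $C|x|^{-3}$ at infinity, because the circulations agree. This proves the first formula in (iii).

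Finally, $\mathcal D(0)=0$, so $u_0^k\to u_0$ strongly in $L^2_{\rm loc}$. For $|x|\ge1$ we have $|u_0^k-u_0|\le C\|\omega_0^k-\omega_0\|_{L^1}|x|^{-2}$. This completes the proof of (i).\qed

\section{Energy defect in the vanishing viscosity limit}

\noindent{\bf Proof of Theorem \ref{thm2}.}
Fix $k$, and let $u^{k,\nu}$ be the smooth solution of the Navier--Stokes equation with viscosity $\nu$ and datum $u_0^k$. Its vorticity is nonnegative by the maximum principle. The difference $U=u^{k,\nu}-u^k$ belongs to $L^2(\R^2)$ and vanishes at $t=0$. The energy estimate for $U$ reads
\[
\frac12\frac d{dt}\|U\|_{L^2}^2\le\|\nabla u^k\|_{L^\infty}\|U\|_{L^2}^2+\nu\|\Delta u^k\|_{L^2}\|U\|_{L^2}.
\]
Hence $\sup_{t\le1}\|U\|_{L^2}\le C_k\nu$. Since the enstrophy does not increase, we also have
\[
\nu\int_0^1\|\nabla u^{k,\nu}\|_{L^2}^2\,dt\le\nu\|\omega_0^k\|_{L^2}^2 .
\]
Choose $\nu_k\le1/k$ so small that both bounds are at most $1/k$, and set $\tilde u^k=u^{k,\nu_k}$. The sequence $u^k(t)$ is bounded in $L^2_{\rm loc}$. Therefore $\tilde u^k(t)$ and $|\tilde u^k(t)|^2$ have the same weak limits as $u^k(t)$ and $|u^k(t)|^2$. These limits are given by Theorem \ref{thm1}.\qed

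\begin{thebibliography}{99}
\bibitem{Arn} V. I. Arnold, Instability of dynamical systems with several degrees of freedom, Soviet Math. Dokl. 5 (1964).
\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, Flexibility of two-dimensional Euler flows with integrable vorticity, preprint, 2024.
\bibitem{CQZ} D. Cao, G. Qin, C. Zou, Co-rotating and traveling vortex sheets for the 2D incompressible Euler equation, arXiv preprint, 2021.
\bibitem{CLLS} A. Cheskidov, M. C. Lopes Filho, H. J. Nussenzveig Lopes, R. Shvydkoy, Energy conservation in two-dimensional incompressible ideal fluids, Comm. Math. Phys. 348 (2016).
\bibitem{Choi} H. Choi, Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity, arXiv:2610.37653.
\bibitem{Cia} G. Ciampa, Energy conservation for 2D Euler with vorticity in $L(\log L)^\alpha$, arXiv:2103.01792.
\bibitem{Coi} M. P. Coiculescu, Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.
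\bibitem{Del} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc. 4 (1991).
\bibitem{DP} L. De Rosa, J. Park, No anomalous dissipation in two-dimensional incompressible fluids, arXiv:2403.04668.
\bibitem{DM} R. J. DiPerna, A. J. Majda, Concentrations in regularizations for 2-D incompressible flow, Comm. Pure Appl. Math. 40 (1987).
\bibitem{GT} V. Gelfreich, D. Turaev, Unbounded energy growth in Hamiltonian systems with a slowly varying parameter, Comm. Math. Phys. 283 (2008).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity, arXiv:2610.40553.
\bibitem{ISG} D. Iftimie, T. C. Sideris, P. Gamblin, On the evolution of compactly supported planar vorticity, Comm. Partial Differential Equations 24 (1999).
\bibitem{Lan} S. Lanthaler, On concentration in vortex sheets, arXiv:2004.01537.
\bibitem{LMP} S. Lanthaler, S. Mishra, C. Par\'es-Pulido, On the conservation of energy in two-dimensional incompressible flows, Nonlinearity 34 (2021).
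\bibitem{LL} E. H. Lieb, M. Loss, Analysis, 2nd ed., Amer. Math. Soc., 2001.
\bibitem{LLT} M. C. Lopes Filho, H. J. Nussenzveig Lopes, E. Tadmor, Approximate solutions of the incompressible Euler equations with no concentrations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 17 (2000).
\bibitem{Maj} A. J. Majda, Remarks on weak solutions for vortex sheets with a distinguished sign, Indiana Univ. Math. J. 42 (1993).
\bibitem{MB} A. J. Majda, A. L. Bertozzi, Vorticity and Incompressible Flow, Cambridge Univ. Press, 2002.
\bibitem{MP} C. Marchioro, M. Pulvirenti, Vortices and localization in Euler flows, Comm. Math. Phys. 154 (1993).
\bibitem{Mel} V. K. Melnikov, On the stability of the center for time-periodic perturbations, Trans. Moscow Math. Soc. 12 (1963).
\bibitem{Mey} D. Meyer, Long time confinement of multiple concentrated vortices, arXiv:2506.01477.
\bibitem{Sch} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, Comm. Partial Differential Equations 20 (1995).
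\bibitem{Shv} R. Shvydkoy, On the energy of inviscid singular flows, J. Math. Anal. Appl. 349 (2009).
\bibitem{Xin} Z. Xin, Analysis of some singular solutions in fluid dynamics, Proceedings of the ICM (Beijing, 2002), arXiv:math/0305016.
\end{thebibliography}

\end{document}
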